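# A single slow bond reduces the current of the asymmetric simple exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the slow bond problem for the partially asymmetric simple exclusion process: for every asymmetry, slowing one bond by any amount strictly reduces the maximal current. This was known for totally asymmetric jumps, through last passage percolation. We replace last passage percolation by a pathwise form of Markov duality, which yields an exact convexity inequality along a backward path.

## 1. Introduction

Fix $q\in(0,1)$. In the asymmetric simple exclusion process (ASEP), particles on $\mathbb Z+\frac12$ jump one step right at rate $1$ and one step left at rate $q$. Jumps onto occupied sites are suppressed. The maximal current is $(1-q)/4$.

Label each bond by its integer midpoint, and change the rates across bond $0$ to $a$ (rightwards) and $b$ (leftwards). Let $\mathcal J_t$ be the net number of particles that have crossed this bond by time $t$. The *slow bond problem* asks whether an arbitrarily weak defect changes the macroscopic current.

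**Previous results.** Janowsky and Lebowitz [JL] posed the problem for the totally asymmetric process (TASEP, $q=b=0$). Their work and Seppäläinen's [Se] showed that strong defects reduce the current. Basu, Sidoravicius and Sly [BSS] proved this for every $a<1$. Basu, Sarkar and Sly [BaSS] then studied the invariant measures, and Sarkar, Sly and Zhang [SSZ] showed that the reduction vanishes faster than every power of $1-a$.

The solution in [BSS] rests on the representation of TASEP as last passage percolation, which fails when $q>0$. For $q>0$, Bahadoran [Ba] describes the hydrodynamics in terms of the unknown maximal current through the defect. To my knowledge, a strict reduction was known only for sufficiently strong defects. It is trivial, for example, when $a<(1-q)/4$.

**Theorem 1.** *Let $0<q<1$, $0\le a<1$ and $b\ge qa$. There is a constant*
$$J<\frac{1-q}{4}$$
*such that, almost surely, $\mathcal J_t/t\to J$ from the step initial condition, and $\limsup \mathcal J_t/t\le J$ from every initial condition.*

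This covers both usual versions of a slow bond, $(a,b)=(r,rq)$ and $(a,b)=(r,q)$, for every $r<1$. It follows that an open interval of densities $\rho$ around $1/2$ is forbidden: if $(1-q)\rho(1-\rho)>J$, no stationary measure approaches the Bernoulli$(\rho)$ measure at $+\infty$ or at $-\infty$. The proof gives no quantitative bound on the reduction.

**Method.** Kuan [K] derives Markov duality from an intertwining relation that holds, after a gauge transformation, at a single vertex. Such relations can be composed in an inhomogeneous environment. We need only the simplest duality function, $q^{h/2}$, where $h$ is the height; for ASEP it goes back to Gärtner [G] and Schütz [Sc]. We refine the local relation so that it also records the step of the dual particle and the new configuration.

The proof has two main parts.

1. The refined relation gives a convexity inequality along a backward path (Section 4). We deduce that a slow bond has an effect of order at least $T^{1/3}$ by time $T$ (Section 5).
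2. We show, in the directed landscape, that any effect of this order grows into a linear one (Sections 6 and 7).

The ideas of averaging over translates of the defect and collecting gains from near-geodesics at many scales come from [BSS]. Backward paths for TASEP appear in, for example, [BF]. Ferrari and Liu [FL] define a different backward path for ASEP and study it numerically.

## 2. Setting and quoted results

Put $v=(1-q)/2$ and $\kappa=\frac12\log(1/q)$.

### Heights

Encode a configuration by $h:\mathbb Z\to\mathbb Z$, with $h(x+1)-h(x)=-1$ if $x+\frac12$ is occupied and $+1$ otherwise. The step initial condition is $h(x)=|x|$. The *up* and *down updates* at $x$ change only the value at $x$:
$$h^{x+}(x)=\min\{h(x-1),h(x+1)\}+1,\qquad h^{x-}(x)=\max\{h(x-1),h(x+1)\}-1 .$$
Both preserve the pointwise order and commute with adding constants. Applied to two functions $h,h'$, they also preserve the property that $h-h'$ is nondecreasing (attractiveness).

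Let $\Pi$ be a Poisson process on $\mathbb Z\times[0,\infty)$ of rate $1+q$ on each line. Mark its points independently *up* with probability $1/(1+q)$ and *down* otherwise. Performing these updates gives ASEP. On a bounded time interval, almost surely infinitely many lines on each side carry no points. So, given $\Pi$, each height depends on finitely many marks.

Let $H(y,s;z,t)$ be the height at $(z,t)$ of the process started from $|\cdot-y|$ at time $s$. Let $H^x$ be the same quantity with the defect placed at bond $x$. Every height function satisfies $h\le h(w)+|\cdot-w|$, so
$$H^x(y,s;z,t)\le H^x(y,s;w,u)+H^x(w,u;z,t)\qquad(s<u<t).\tag{1}$$
Also $|H^x(0,0;0,t)-H^x(x,0;x,t)|\le2|x|$. By the subadditive ergodic theorem, the limit $J$ in Theorem 1 exists and
$$2J=\inf_{t>0}\ t^{-1}\,\mathbb E H^x(0,0;0,t)\qquad\text{for every }x\in\mathbb Z.\tag{2}$$
The bound for general initial conditions follows from $h_0\le h_0(0)+|\cdot|$.

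It remains to prove $2J<v$. The case $a=0$ is trivial, and extra down updates only lower heights. **We therefore assume from now on that $(a,b)=(r,rq)$ with $0<r<1$.** The defect then just thins $\Pi$ on one line.

### The directed landscape

We write $\mathcal L(y,s;z,t)$ for the directed landscape [DOV] and use the following standard facts, collected in [DSV, Sections 2–3].

- $\mathcal L$ is continuous, has independent increments in time, and satisfies $\mathcal L(y,s;z,t)=\max_w[\mathcal L(y,s;w,u)+\mathcal L(w,u;z,t)]$.
- Its law is invariant under translations, shears and $1{:}2{:}3$ scaling. The variable $\mathcal L(y,0;z,1)+(y-z)^2$ has the GUE Tracy–Widom law.
- Almost surely, on bounded time intervals,
$$\Big|\mathcal L(y,s;z,t)+\frac{(y-z)^2}{t-s}\Big|\le C(t-s)^{1/4}\log^2(2+|y|+|z|)\tag{3}$$
with a finite random $C$.
- The length $\ell(\sigma)$ of a continuous path is the infimum, over partitions, of the sum of $\mathcal L$ along the partition. A geodesic is a path whose length equals $\mathcal L$ of its endpoints.
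- Leftmost and rightmost geodesics always exist, and the geodesic between fixed points is almost surely unique. Geodesics with strictly ordered endpoints are ordered. If the endpoints converge, the geodesics converge along subsequences to geodesics.

We also quote five results.

**(F1)** [ACH, Theorem 1.1] As $T\to\infty$,
$$\mathcal S^T(y,z)=(vT)^{-1/3}\Big[vT-H\big(\lfloor2(vT)^{2/3}y\rfloor,0;\lfloor2(vT)^{2/3}z\rfloor,T\big)\Big]$$
converges in law, locally uniformly, to $\mathcal L(y,0;z,1)$.

**(F2)** For $T\ge1$ and $s\ge 0$, $\ \mathbb P\big(H(0,0;0,T)\ge vT+sT^{1/3}\big)\le Ce^{-cs}$. See [ACG, Section 3 and appendices], where the identity of [BO] reduces this tail to the known one for TASEP (see [LR]).

**(F3)** [CH] The process $\mathcal L(0,0;\cdot,1)$ is the top curve of a nonintersecting ensemble of continuous curves. Given its values outside a bounded interval and the second curve, it is a Brownian bridge on that interval conditioned to stay above the second curve.

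**(F4)** [BGH] Almost surely, there are $y,z$ with two distinct geodesics from $(y,0)$ to $(z,1)$.

**(F5)** [DSV, Theorem 1.1 and the accompanying asymptotic independence theorem] Let $\gamma$ be the geodesic between two fixed points. Each *window* $[\tau,\tau+\varepsilon^3]$ in the interior of its time interval has a random *centre* $x_*$, independent of the landscape inside the window, with the following property. Put
$$\widehat{\mathcal L}(y,s;z,t)=\varepsilon^{-1}\mathcal L(x_*+\varepsilon^2y,\tau+\varepsilon^3s;\,x_*+\varepsilon^2z,\tau+\varepsilon^3t),\qquad 0\le s<t\le1,$$
$$\hat e=\varepsilon^{-2}\big(\gamma(\tau)-x_*,\ \gamma(\tau+\varepsilon^3)-x_*\big).$$
If $\varepsilon\to0$ and $\tau$ converges to an interior time, then $(\widehat{\mathcal L},\hat e)$ converges in law to $(\mathcal L,e)$. Here $e$ is the unique maximizer of
$$(y,z)\mapsto \mathcal B(y)-\mathcal R(y)+\mathcal L(y,0;z,1)-\mathcal B(z)-\mathcal R(z),\tag{4}$$
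where $\mathcal B$ is a two-sided Brownian motion, $\mathcal R$ is a two-sided Bessel-3 process, and $\mathcal B,\mathcal R,\mathcal L$ are independent. Windows converging to distinct times have independent limits.

In [DSV], (F5) is stated for the geodesic from $(0,0)$ to $(0,1)$. The general case follows from the symmetries, since a fixed shear has slope $O(\varepsilon)$ after rescaling.

Note that $\widehat{\mathcal L}$ has exactly the law of the landscape. By Lusin's theorem, *Borel functions of a coordinate whose law is fixed may be included in any convergence in law*. We use this twice.

## 3. Censoring

The following is the Peres–Winkler censoring inequality [PW] for multi-species ASEP; compare [La] for the symmetric case.

**Lemma 2.** *Let $\Pi'\subset\Pi''\subset\Pi$ be chosen independently of the marks. The array $(H(y,0;z,t))_{y,z}$ built from $\Pi'$ is stochastically dominated by the array built from $\Pi''$.*

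*Proof.* It suffices to test against bounded increasing functions of finitely many entries. Condition on the point sets. We are left with a finite sequence of updates, and it suffices to delete one of them.

Encode all the processes by one permutation $\sigma$ of $\mathbb Z+\frac12$, initially the identity: in the process started from $|\cdot-y|$, site $e$ is occupied if and only if $\sigma(e)<y$. An up update at $x$ sorts $\sigma(x-\frac12),\sigma(x+\frac12)$ in decreasing order. A down update sorts them in increasing order. Only a fixed finite interval is permuted. Order these permutations by comparing all their heights. The identity is the least element.

Let $P_x$ be the Markov operator of an update at $x$ with a random mark. It preserves both increasing and decreasing functions. For the measure $\pi(\sigma)\propto q^{-\mathrm{inv}(\sigma)}$, it is the conditional expectation given the pair consisting of $\sigma$ and its swap at $x$. In particular it is self-adjoint.

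Hence the density $f$ of the law just before the chosen update, with respect to $\pi$, is decreasing. The expected value $g$ of the test function, given the state just after that update, is increasing. The two members of each pair are comparable, so $f$ and $g$ have nonpositive covariance on each pair. Therefore $\pi(fg)\le\pi(f\,P_xg)$, which is the claim. ∎

## 4. Duality along a path

Fix $T$, and let $h_t$ be ASEP without defect, started from $h_0(x)=|x|$.

At each point $(x,t)\in\Pi$, draw an *arrow* to a neighbour $x\pm1$. At an up point choose the neighbour where $h_{t-}$ is smaller, and at a down point the one where it is larger. Break ties with independent fair coins.

The *backward path* $X$ starts at $X_T=0$, runs backwards in time and follows every arrow it meets. The points of $\Pi$ it meets are its *steps*. At a step $(x,t)$ we have $X_t=x$, and $X_{t-}$ is the target of the arrow. The quantity $h_t(X_t)$ changes by $\pm1$ at steps and is otherwise constant. Let $N$ be the number of steps, and put
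$$A=h_T(0)-h_0(X_0),\qquad\text{so that } |A|\le N .$$

### The local relation

Consider one update at $x$, taking $h$ to $\tilde h$. For $y=x\pm1$ and any function $F\ge0$,
$$\mathbb E\Big[q^{(\tilde h(x)-h(y))/2}\,\mathbf 1\{\text{the arrow points to }y\}\,F(\tilde h)\Big]=\frac{\sqrt q}{1+q}\cdot\frac{F(h^{x+})+F(h^{x-})}{2}.\tag{5}$$

To check this, suppose first that $h(x-1)\ne h(x+1)$. Then $h^{x+}=h^{x-}=h$. The left side is $\frac1{1+q}q^{1/2}F(h)$ for the lower neighbour and $\frac q{1+q}q^{-1/2}F(h)$ for the higher one. If instead $h(x-1)=h(x+1)$, the left side is
$$\tfrac12\Big[\tfrac1{1+q}q^{1/2}F(h^{x+})+\tfrac q{1+q}q^{-1/2}F(h^{x-})\Big].$$
In each case (5) holds.

Taking $F=1$ and multiplying by $q^{h(y)/2}$, then summing over $y$, gives the usual local duality relation. The extra information in (5) is that the reweighted update is still monotone.

Call a trajectory $\chi$ on $[t,T]$ *compatible* with $\Pi$ if $\chi_T=0$ and $\chi$ makes a nearest-neighbour jump at exactly the points of $\Pi$ that it meets in $(t,T]$.

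**Lemma 3.** *(a) For every compatible $\chi$, the function*
$$h\mapsto q^{-h(\chi_t)/2}\ \mathbb P\big(X=\chi\text{ on }[t,T]\ \big|\ \Pi,\ h_t=h\big)$$
*is nondecreasing.*

*(b) Let $Y$ be the random walk run backwards from $Y_T=0$, jumping at rate $\sqrt q$ in each direction. For every functional $\Psi\ge0$,*
$$\mathbb E\big[e^{-\kappa A}\Psi(X)\big]=e^{-(1-\sqrt q)^2T}\,\mathbb E\Psi(Y).$$

*Proof.* Suppose $\chi$ has $n$ steps. The event $\{X=\chi\}$ prescribes the arrows at these $n$ points. Applying (5) at each of them gives
$$\mathbb E\Big[q^{(h_T(0)-h(\chi_t))/2}F(h_T)\mathbf 1\{X=\chi\}\ \Big|\ \Pi,\ h_t=h\Big]=\Big(\frac{\sqrt q}{1+q}\Big)^n\,\mathbb E^\chi_hF(h_T).$$
Under $\mathbb E_h^\chi$ the process starts from $h$, the marks at the steps of $\chi$ are fair, and the other marks keep their law. This evolution is monotone in $h$. Taking $F(h_T)=q^{-h_T(0)/2}$ proves (a).

For (b), take $t=0$ and $F=1$. For a given sequence of $n$ directions, the jump times of compatible trajectories have intensity $(1+q)^ne^{-(1+q)T}dt_1\cdots dt_n$. The weighted intensity is therefore $q^{n/2}e^{-(1+q)T}$. The corresponding density for $Y$ is $q^{n/2}e^{-2\sqrt qT}$. ∎

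### A convexity inequality

Let $h'$ be a second height process with a deterministic initial condition. It uses the same marked points, except that it ignores a set of *deleted* points. This set is determined by $\Pi$ and an independent random element $\zeta$. Put $D_t=h_t-h'_t$.

Let $f:\mathbb R\to\mathbb R$ be Lipschitz and nondecreasing, with
$$q\,[f(d+2)-f(d)]\le f(d)-f(d-2)\qquad\text{for all }d.\tag{6}$$
The process $f(D_t(X_t))$ changes only at steps. Let $\xi=f(D_t(X_t))-f(D_{t-}(X_{t-}))$ be its jump at a step.

**Lemma 4.** *Let $0\le s<u\le T$, and let $\mathcal E$ be an event determined by $\zeta$ and $X_u$. Then*
$$\mathbb E\Big[\mathbf 1_{\mathcal E}\sum_{\text{undeleted steps in }(s,u]}\xi\Big]\ge0 .$$

*Proof.* Since $A\le N$, Lemma 3(b) gives
$$\mathbb Ee^{N}\le\mathbb E\big[e^{-\kappa A}e^{(1+\kappa)N}\big]\le e^{C_0T},\qquad\text{hence}\qquad \mathbb EN\le C_0T,\tag{7}$$
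with $C_0=C_0(q)$. The jumps $\xi$ are bounded, so the sum is integrable.

Condition on $\Pi$ and $\zeta$, and fix an undeleted point $(x,t)$ with $s<t\le u$. Condition also on the marks and coins before time $t$, and write $h,h',D$ for the values at time $t-$. We show that $\xi\,\mathbf 1_{\mathcal E}\mathbf 1\{X_t=x\}$ has nonnegative conditional mean.

The event $\mathcal E\cap\{X_t=x\}$ is a disjoint union of events $\{X=\chi\text{ on }[t,T]\}$ with $\chi_t=x$. Given in addition the mark and coin at $(x,t)$, its probability is therefore a function $w(h_t)$. By Lemma 3(a), $h\mapsto q^{-h(x)/2}w(h)$ is nondecreasing.

*Case 1: $h(x-1)=h(x+1)$.* Here $h^{x+}(x)=h^{x-}(x)+2$, so $w(h^{x+})\ge q\,w(h^{x-})$. The new value of $D(x)$ is the larger of $D(x\pm1)$ after an up update and the smaller after a down update. Averaging over the mark and the coin gives
$$\frac{w(h^{x+})-q\,w(h^{x-})}{2(1+q)}\ \big|f(D(x+1))-f(D(x-1))\big|\ \ge0 .$$

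*Case 2: $h(x-1)\ne h(x+1)$.* Neither update changes $h$. Let $l$ be the lower and $m$ the higher neighbour for $h$.

If $h'(l)\le h'(m)$, the new value of $D(x)$ is $D(l)$ after an up update and $D(m)$ after a down update. So $\xi=0$.

Otherwise neither update changes $h'$. With $d=D(x)$ we have $D(l)=d-2$ and $D(m)=d+2$, and the mean is
$$\frac{w(h)}{1+q}\Big([f(d)-f(d-2)]-q\,[f(d+2)-f(d)]\Big).$$
This is nonnegative by (6). ∎

In last passage percolation, a perturbed passage time can be bounded by evaluating it on the unperturbed geodesic. Lemma 4 is our substitute for that bound.

## 5. A slow bond has an effect of order $T^{1/3}$

Let $T$ be a multiple of $L\ge1$, and cut $(0,T]$ into the *blocks* $((k-1)L,kL]$. For block $k$, let

- $N_k$ be the number of steps,
- $A_k$ be the increment of $h_t(X_t)$,
- $V_k=|X_{kL}-X_{(k-1)L}|$.

Put $V=\sum_kV_k$.

**Lemma 5.** *There are $c_0>0$ and $L_0$, depending only on $q$, such that for each $L\ge L_0$:*

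*(a) $\mathbb E[A-V]\ge c_0T$ for all large $T$.*

*(b) For every $\eta>0$ there is $M$ such that $\mathbb E\sum_kN_k\mathbf 1\{|X_{kL}|>MT^{2/3}\}\le\eta T$ for all large $T$.*

*Proof.* By Lemma 3(b) and Jensen's inequality, every integrable functional $\Phi$ satisfies
$$\mathbb E\Phi(X)\le\kappa\,\mathbb EA+\log\mathbb Ee^{\Phi(Y)}-(1-\sqrt q)^2T.\tag{8}$$
By (F2), $\mathbb EA\le\mathbb Eh_T(0)\le\frac54vT$ for large $T$.

(a) Take $\Phi=\beta\kappa V$ with $0<\beta<1$, and use $e^{|z|}\le e^z+e^{-z}$ in each block. Then (8) gives
$$\beta\kappa\,\mathbb EV\le\kappa\,\mathbb EA+\frac TL\log2-\psi(\beta)T,\qquad \psi(\beta)=1+q-2\sqrt q\cosh(\beta\kappa).$$
We have $\psi(1)=0$ and $\psi'(1)=-2v\kappa$. So we can fix $\beta<1$ with $\psi(\beta)\ge\frac74v\kappa(1-\beta)$. It follows that
$$\beta\,\mathbb E[A-V]\ge\Big(\frac{(1-\beta)v}2-\frac{\log2}{\kappa L}\Big)T,$$
which proves (a).

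(b) Apply (8) to $\Phi=\lambda\sum_kN_k\mathbf 1\{N_k>m\}$. For the walk $Y$, the $N_k$ are independent Poisson variables. Choosing first $\lambda$ large and then $m$ large gives
$$\mathbb E\sum_kN_k\mathbf 1\{N_k>m\}\le\eta T/2.$$
It now suffices to prove that for every $\eta'>0$ there is $M$ with
$$\mathbb P(|X_s|>MT^{2/3})\le\eta'\qquad\text{for all large }T\text{ and all }s\in[\eta'T,T].\tag{9}$$

Apply Lemma 4 with no deleted points and with
$$h'_0=\big|\cdot-\lfloor2(vT)^{2/3}\rfloor\big|,\qquad f(d)=\min\big\{1,\ e^{\kappa(d-B(vT)^{1/3})}\big\}.$$
This $f$ satisfies (6), because $f'(d+2)\le q^{-1}f'(d)$ almost everywhere. By attractiveness, $D_s$ is nondecreasing in space. Hence, for $W=\lfloor2(vT)^{2/3}M'\rfloor$,
$$\begin{aligned}\mathbb P(X_s\ge W)&\le\mathbb P\big(D_s(W)<B(vT)^{1/3}\big)+\mathbb Ef(D_s(X_s))\\&\le\mathbb P\big(D_s(W)<B(vT)^{1/3}\big)+\mathbb Ef(D_T(0)).\end{aligned}$$

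By (F1), $D_T(0)/T^{1/3}$ is tight. So the last term is small once $B$ is large. Again by (F1), if $s/T\to\tau\in[\eta',1]$, then $(vT)^{-1/3}D_s(W)$ converges in law to
$$\mathcal L(1,0;M',\tau)-\mathcal L(0,0;M',\tau).$$
This equals $(2M'-1)/\tau$ plus $\tau^{1/3}$ times a difference of two Tracy–Widom variables. So the first term is small once $M'$ is large, uniformly in $\tau$. Reflection symmetry gives the other tail, and (9) follows. ∎

**Proposition 6.** *There are $c>0$, a sequence $T\to\infty$ and integers $x_T$ such that*
$$\mathbb EH(0,0;0,T)-\mathbb EH^{x_T}(0,0;0,T)\ge cT^{1/3}.$$

*Proof.* Choose an integer $R$ with $(2R+1)c_0/2\ge2C_0+1$. Then choose $L\ge L_0$ with $2R/L\le c_0/4$. Take $M$ from Lemma 5(b) with $\eta=c_0/4$.

*Reduction to rare closures.* Let $P$ and $P'$ be Poisson variables with means $(1+q)L$ and $r(1+q)L$. The ratio $\mathbb P(P'\ge j)/\mathbb P(P\ge j)$ is less than $1$ for every $j\ge1$ and tends to $0$. So it is bounded by $1-\delta$ for some $\delta>0$.

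Let $\zeta_k$ be independent Bernoulli$(\delta)$ variables. Fix $x$, and delete all points on line $x$ in the blocks with $\zeta_k=1$. The number of surviving points in a block stochastically dominates $P'$. Given their number, the points are uniformly distributed. So the slow bond's point process can be realized as a subset of the surviving points.

Let $h'$ start from $|\cdot|$ and use the surviving points. By Lemma 2,
$$\mathbb EH(0,0;0,T)-\mathbb EH^x(0,0;0,T)\ge\mathbb ED_T(0).\tag{10}$$

*One block.* We have $D_T(0)=\sum_k\Xi_k$, where $\Xi_k$ is the increment of $D_t(X_t)$ over block $k$. Let
$$\mathcal E_k=\{\zeta_k=1,\ |X_{kL}-x|\le R\}.$$
On $\mathcal E_k$, the height $h'(x)$ is constant during the block. Since $h'$ is $1$-Lipschitz in space, $h'_t(X_t)$ increases by at most $2R+V_k$. Thus
$$\Xi_k\ge Z_k:=A_k-V_k-2R\qquad\text{on }\mathcal E_k .$$

On the complement of $\mathcal E_k$, apply Lemma 4 with $f(d)=d$ to the undeleted steps, and use $\xi\ge-2$ at the deleted ones. Let $N(x)$ be the number of steps on line $x$. Since $\zeta$ is independent of $(h,X)$,
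$$\mathbb ED_T(0)\ge\delta\,\mathbb E\Big[\sum_kZ_k\mathbf 1\{|X_{kL}-x|\le R\}-2N(x)\Big].\tag{11}$$

*Averaging over $x$.* The variables $Z_k$ and the path $X$ do not depend on $x$. Sum (11) over $|x|\le MT^{2/3}+R$. Since $Z_k\le N_k$, the sum of the right sides is at least
$$\delta\Big[(2R+1)\,\mathbb E\sum_k\big(Z_k-N_k\mathbf 1\{|X_{kL}|>MT^{2/3}\}\big)-2\,\mathbb EN\Big].$$
By Lemma 5 and (7), this is at least $\delta T\,[(2R+1)c_0/2-2C_0]\ge\delta T$. There are $O(T^{2/3})$ values of $x$, so one of them contributes at least $cT^{1/3}$. Now apply (10). ∎

## 6. Pinning in the directed landscape

Put $\mathcal S_i=\mathcal L(\cdot,i-1;\cdot,i)$. Fix $\alpha>0$ and a Borel set $\mathcal A$ with $\mathbb P(\mathcal S_1\in\mathcal A)>0$. Define the *bonus*
$$B_i(x)=\alpha\,\mathbf 1\{\mathcal S_i(x+\cdot,x+\cdot)\in\mathcal A\}.$$
For $x\in\mathbb R$ and integers $s<t$, let
$$\mathcal M_x(y,s;z,t)=\sup\ \sum_{i=s+1}^t\Big[\mathcal S_i(z_{i-1},z_i)+B_i(x)\mathbf 1\{z_{i-1}=z_i=x\}\Big].$$
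The supremum is over real sequences with $z_s=y$ and $z_t=z$.

**Theorem 7.** *There is a positive integer $K$ with $\mathbb E\,\mathcal M_0(0,0;0,K)>0$.*

### Windows along a geodesic

For a path $\sigma$, let $\mu_\sigma$ be its occupation measure, so $\mu_\sigma(\phi)=\int\phi(\sigma(t))\,dt$. Let $d(\sigma)\ge0$ be its *deficit*: $\mathcal L$ of its endpoints minus $\ell(\sigma)$.

Let $\mathcal G$ be a Borel set of landscapes on $[0,1]$ of positive probability. Let $O\subset\mathbb R^2$ be nonempty, open and bounded. Along the geodesic $\gamma$ between two fixed points, consider the interior windows $[j\varepsilon^3,(j+1)\varepsilon^3]$, with centres $x_j$. Call a window *good* if $\widehat{\mathcal L}\in\mathcal G$ and $\hat e\in O$.

**Lemma 8.** *There is $p>0$, depending only on $\mathcal G$ and $O$, such that for every nonnegative $\phi\in C_c(\mathbb R)$,*
$$\varepsilon^3\sum_{j\text{ good}}\phi(x_j)\ge p\,\mu_\gamma(\phi)-o(1)$$
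*as $\varepsilon\to0$, where the error tends to zero in probability.*

*Proof.* Take a continuous function $0\le g\le\mathbf 1_O$ that is not identically zero. Put $p=\mathbb E[\mathbf 1_{\mathcal G}(\mathcal L)g(e)]$, with $e$ as in (F5).

First we show $p>0$. Choose $y_0\ne z_0$ with $g(y_0,z_0)>0$. Choose a smooth compactly supported function $k$ with a unique maximum at $y_0$ and a unique minimum at $z_0$. Replacing $\mathcal B$ by $\mathcal B+mk$ adds $m(k(y)-k(z))$ to (4). Since (4) is bounded above, the maximizer tends almost surely to $(y_0,z_0)$ as $m\to\infty$. By the Cameron–Martin theorem, $\mathcal B+mk$ and $\mathcal B$ have equivalent laws. Hence $p>0$.

Let $I_j=\mathbf 1_{\mathcal G}(\widehat{\mathcal L})g(\hat e)$, evaluated in window $j$. By (F5) and the remark after it, $\mathbb E[(I_j-p)(I_{j'}-p)]\to0$ whenever the two windows converge to distinct interior times. By bounded convergence, $\varepsilon^3\sum(I_j-p)\to0$ in $L^2$ when the sum runs over the windows in any fixed time interval. Since $\phi\circ\gamma$ is continuous,
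$$\varepsilon^3\sum_jI_j\,\phi(\gamma(j\varepsilon^3))\to p\,\mu_\gamma(\phi)\qquad\text{in probability.}$$
Finally, $I_j\le\mathbf 1\{j\text{ good}\}$, and $|x_j-\gamma(j\varepsilon^3)|=O(\varepsilon^2)$ for good windows. ∎

### Proof of Theorem 7

Suppose that $\mathbb E\mathcal M_0(0,0;0,K)\le0$ for all $K$. By translation invariance, $\mathbb E\mathcal M_x(x,s;x,t)\le0$ for all $x,s,t$. Put $\Delta_x=\mathcal M_x-\mathcal L\ge0$. For points $u=u_0,\dots,u_n=w$ at increasing integer times, concatenation gives
$$\Delta_x(u;w)\ge\sum_j\Delta_x(u_{j-1};u_j)-\Big[\mathcal L(u;w)-\sum_j\mathcal L(u_{j-1};u_j)\Big].\tag{12}$$

**Step 1: a scaling limit of the gain.** For $u=(y,s)$, write $u_K=(K^{2/3}y,Ks)$. Let $K$ run through the factorials, so that rational times eventually become integers. For rational points $u=(y,s)$ and $w=(z,t)$ with $s<t$, define
$$\nu^K_{u,w}(dx)=K^{-1/3}\Delta_{K^{2/3}x}(u_K;w_K)\,dx .$$
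Let $\mathcal L_K(u;w)=K^{-1/3}\mathcal L(u_K;w_K)$, which is again a directed landscape.

Join $(x,s-1)_K$ to $(x,t+1)_K$ through $u_K$ and $w_K$. Our assumption then bounds the expected density of $\nu^K_{u,w}$ at $x$ by
$$-\mathbb E\big[\mathcal L(x,s-1;u)+\mathcal L(u;w)+\mathcal L(w;x,t+1)\big].$$
This is locally bounded in $x$ and does not depend on $K$. So the measures are tight in the vague topology.

Along a subsequence, $(\mathcal L_K,(\nu^K_{u,w})_{u,w})$ converges in law. Denote the limit by $(\mathcal L,(\nu_{u,w})_{u,w})$. Each $\nu_{u,w}$ is locally finite. By (12), almost surely for every rational chain $u=u_0,\dots,u_n=w$,
$$\nu_{u,w}\ge\sum_j\nu_{u_{j-1},u_j}-\Big[\mathcal L(u;w)-\sum_j\mathcal L(u_{j-1};u_j)\Big]\mathrm{Leb}.\tag{13}$$

Call $\theta\ge0$ *admissible* if almost surely $\nu_{u,w}\ge\theta\mu_\gamma$ for all rational $u,w$, where $\gamma$ is the geodesic from $u$ to $w$. By local finiteness, the admissible numbers form a bounded closed interval $[0,\theta^*]$. Steps 2 and 3 contradict this.

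**Step 2: some positive number is admissible.** In the original landscape, $\Delta_x(y,0;z,3)$ is at least
$$Q_x(y,z)=\big[\mathcal S_1(y,x)+\mathcal S_2(x,x)+\mathcal S_3(x,z)+B_2(x)-\mathcal L(y,0;z,3)\big]_+ .$$
We claim that $\mathbb P(Q_x(0,0)>0)>0$ for each $x$.

Condition on $\mathcal S_2$, on the event $B_2(x)=\alpha$. By continuity and (3), there are $\rho,C>0$ such that for all $y',z'$,
$$\mathcal S_2(y',z')\le\mathcal S_2(x,x)+\tfrac\alpha4+\omega(y')+\omega(z'),\qquad \omega(y')=C(1+|y'|)\,\mathbf 1\{|y'-x|\ge\rho\}.$$
By (3), $\mathcal S_1(0,\cdot)+\omega$ is bounded above. Resample $\mathcal S_1(0,\cdot)$ on $(x-\rho,x+\rho)$ using (F3). With positive probability it stays close to a function with a very high maximum at $x$, and then
$$\mathcal S_1(0,y')+\omega(y')\le\mathcal S_1(0,x)+\tfrac\alpha4\qquad\text{for all }y'.$$
The same holds independently for $\mathcal S_3(\cdot,0)$. On these events the composition law gives $Q_x(0,0)\ge\alpha/4$. This proves the claim.

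Thus $\int_{-1}^1Q_x(0,0)\,dx$ has positive mean. The function $\int_{-1}^1Q_x(y,z)\,dx$ is continuous in $(y,z)$. So there are $c>0$, a bounded open set of pairs $(y,z)$ and an event of positive probability on which
$$\int_{-1}^1\Delta_x(y,0;z,3)\,dx\ge c\qquad\text{for all these }(y,z).$$
Rescaling $[0,3]$ to $[0,1]$ turns the event and the set into a pair $(\mathcal G,O)$.

Apply Lemma 8 to the geodesic $\gamma$ from $u$ to $w$ in $\mathcal L_K$, with $\varepsilon^3=3/K$. Along a geodesic the bracket in (12) vanishes. So each good window contributes to $\nu^K_{u,w}$ a mass of at least $c/K$, located within $\varepsilon^2$ of its centre. Therefore
$$\nu^K_{u,w}(\phi)\ge\tfrac{cp}3\,\mu_\gamma(\phi)-o(1)$$
in probability, for every nonnegative $\phi\in C_c(\mathbb R)$. The variable $\mu_\gamma(\phi)$ is a Borel function of $\mathcal L_K$, whose law is fixed. So the inequality passes to the limit, and $cp/3$ is admissible.

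**Step 3: if $\theta>0$ is admissible, so is a larger number.**

*(i) General paths.* A *polygon* is a finite concatenation of leftmost geodesics whose interior vertices are rational. Every path $\sigma$ of finite length is a uniform limit of polygons $\sigma_n$ with the same endpoints and with $\limsup d(\sigma_n)\le d(\sigma)$. To see this, take a fine partition of $\sigma$ and move its interior points slightly to rational points. By (3), geodesics between nearby points of a bounded set have uniformly small diameter.

Apply (13) and admissibility to these polygons. Almost surely, for all rational $u,w$ and every path $\sigma$ of finite length from $u$ to $w$,
$$\nu_{u,w}\ge\theta\mu_\sigma-d(\sigma)\,\mathrm{Leb}.\tag{14}$$

*(ii) A profitable detour.* Let $\gamma_{y,z}$ be the leftmost geodesic from $(y,0)$ to $(z,1)$. For a path $\sigma$ with the same endpoints, define the signed measure
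$$m_\sigma=\theta(\mu_\sigma-\mu_{\gamma_{y,z}})-d(\sigma)\,\mathrm{Leb}.$$
We claim that there are $c>0$, a function $\phi_0\in C_c(\mathbb R)$ with $0\le\phi_0\le1$, and a pair $(\mathcal G,O)$ such that
$$\text{on }\mathcal G,\text{ every }(y,z)\in O\text{ admits a polygon }\sigma\text{ with }m_\sigma(\phi_0)>c.\tag{15}$$

By (F4), almost surely some pair $(y_0,z_0)$ has distinct leftmost and rightmost geodesics $\gamma^-\le\gamma^+$. Their occupation measures are probability measures with different means. So $\mu_{\gamma^+}(\phi_0)>\mu_{\gamma^-}(\phi_0)$ for some $\phi_0$ in a fixed countable dense family.

Let $(y,z)\to(y_0,z_0)$ with $y<y_0$ and $z<z_0$. Then $\gamma_{y,z}\le\gamma^-$, and all limit points are geodesics, so $\gamma_{y,z}\to\gamma^-$.

Let $\sigma$ follow $\gamma^+$ during $[\rho,1-\rho]$, and join it to $(y,0)$ and $(z,1)$ by geodesics. Then $\mu_\sigma(\phi_0)\ge\mu_{\gamma^+}(\phi_0)-2\rho$, and $d(\sigma)\to0$ by continuity of $\mathcal L$. So, for a small fixed $\rho$, $m_\sigma(\phi_0)$ exceeds a positive rational $c$ throughout some open rational rectangle $O$. By (i), we may replace $\sigma$ by a polygon.

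There are countably many triples $(c,\phi_0,O)$. For each, the set of landscapes with the property in (15) is coanalytic, hence universally measurable. One of these sets has positive probability, and it contains a Borel set $\mathcal G$ of positive probability. This proves the claim.

*(iii) Adding the detours.* Fix rational $u,w$, with unique geodesic $\gamma$. Its restriction to each window is the unique geodesic between its endpoints there. In each good window $j$, (15) provides a replacement $\sigma_j$ for this piece $\gamma_j$. Put
$$m_j=\theta(\mu_{\sigma_j}-\mu_{\gamma_j})-d(\sigma_j)\,\mathrm{Leb}.$$
Occupation times scale as $\varepsilon^3$, deficits as $\varepsilon$, and space as $\varepsilon^2$. So both terms of $m_j$ scale as $\varepsilon^3$. Hence the positive part $m_j^+$ has mass at least $c\varepsilon^3$ within $O(\varepsilon^2)$ of $x_j$.

For any set $S$ of good windows, make the replacements in $S$ and apply (14):
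$$\nu_{u,w}-\theta\mu_\gamma\ge\sum_{j\in S}m_j .$$
Take densities with respect to a common dominating measure, and maximize pointwise over the finitely many sets $S$. This gives
$$\nu_{u,w}-\theta\mu_\gamma\ge\sum_{j\text{ good}}m_j^+ .$$
Let $\varepsilon\to0$. By Lemma 8, $\nu_{u,w}\ge(\theta+cp)\mu_\gamma$ almost surely. Neither $c$ nor $p$ depends on $u,w$, so $\theta+cp$ is admissible.

By Step 2, $\theta^*>0$. Step 3 applied to $\theta^*$ contradicts its maximality. ∎

## 7. Proof of Theorem 1

Suppose that $2J\ge v$. Take $T$ and $x=x_T$ from Proposition 6.

The arrays $H^x(\cdot,(i-1)T;\cdot,iT)$, $i\ge1$, are independent and identically distributed. By Lemma 2 and Strassen's theorem, we can couple each of them with a copy $\tilde H_i$ of the array $H(\cdot,0;\cdot,T)$ that dominates it entrywise. We do this independently for different $i$.

Let $\mathcal S_i^T$ be the rescaling of $\tilde H_i$ as in (F1), and put
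$$G^T_i=(vT)^{-1/3}\big[\tilde H_i(0,0)-H^x(0,(i-1)T;0,iT)\big]\ge0 .$$
By Proposition 6, $\mathbb EG_i^T\ge c$ for some $c>0$ independent of $T$.

Fix $K$ and a finite set $F\subset\mathbb Q$ containing $0$. Define
$$Z^T=\max\ \sum_{i=1}^K\Big[\mathcal S_i^T(z_{i-1},z_i)+G_i^T\,\mathbf 1\{z_{i-1}=z_i=0\}\Big],$$
where the maximum is over sequences in $F$ with $z_0=z_K=0$. By (1),
$$(vT)^{1/3}Z^T\le vKT-H^x(0,0;0,KT).$$
So (2) and our assumption give
$$\mathbb EZ^T\le0.\tag{16}$$

By (F1), along a subsequence $(\mathcal S^T_1,G^T_1)$ converges in law to a pair $(\mathcal S_1,G)$ with $G\in[0,\infty]$. The variables to which we apply Fatou's lemma below are all at least $\sum_i\mathcal S^T_i(0,0)$. The negative part of this sum is uniformly integrable by (F2), which justifies those applications.

*Case 1: $\mathbb P(G>0)>0$.* Choose $\alpha>0$ and a Borel set $\mathcal A$ of positive probability such that $\mathbb E[G\wedge1\mid\mathcal S_1]\ge\alpha$ when $\mathcal S_1\in\mathcal A$. In (16), replace $G_i^T$ by $G_i^T\wedge1$ and pass to the limit. Then apply Jensen's inequality conditionally on $\mathcal S_1,\dots,\mathcal S_K$, and let $F$ increase to $\mathbb Q$. We obtain
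$$\mathbb E\mathcal M_0(0,0;0,K)\le0\qquad\text{for every }K.$$
This contradicts Theorem 7.

*Case 2: $G=0$ almost surely.* The event $\Omega_T=\{\max_{i\le K}G_i^T>1\}$ has probability tending to $0$, while
$$\liminf\ \mathbb E\big[G^T_1\mathbf 1\{G^T_1>1\}\big]\ge c.$$
Let $Z_0^T$ equal $\sum_i\mathcal S_i^T(0,0)$ on $\Omega_T$. Off $\Omega_T$, let it equal the maximum defining $Z^T$ with all $G_i^T$ set to $0$. Then
$$Z^T\ge Z^T_0+\sum_{i=1}^KG_i^T\mathbf 1\{G_i^T>1\}.$$
Pass to the limit in (16) and let $F$ increase to $\mathbb Q$. This gives
$$0\ge\mathbb E\mathcal L(0,0;0,K)+cK=K^{1/3}\,\mathbb E\mathcal L(0,0;0,1)+cK,$$
which is false for large $K$.

Hence $2J<v$, that is, $J<(1-q)/4$. ∎
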